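\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Qtr}{\mathbb Q^{\mathrm{tr}}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\FP}{FPdim}

\title{Fusion categories are totally real up to square roots}
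\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Morrison and Snyder found two fusion categories which are not cyclotomic, each of which needs the square root of a real cyclotomic number. We show that, beyond totally real numbers, nothing else is ever needed. Every fusion category over $\C$ can be completely defined over a field $F(\sqrt{b_1},\dots,\sqrt{b_n})$, where $F$ is a totally real number field and the $b_i$ lie in the real cyclotomic field generated by the dimensions. In particular, the absolute Galois group of $\Q$ does not act faithfully on fusion categories.
\end{abstract}

\maketitle

\section{Introduction}

Etingof, Nikshych and Ostrik \cite[\S 2]{ENO} proved that every fusion category over $\C$ is defined over a number field, and asked whether a cyclotomic field always suffices. Morrison and Snyder \cite{MS} showed that it does not. This leaves open the underlying question: which algebraic numbers do fusion categories need? They might need all of them, as dessins d'enfants do. In that case $\Gal(\Qbar/\Q)$ would act faithfully on fusion categories.

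The following results bear on this question. (The terminology is recalled in Section \ref{sec:background}.)
\begin{itemize}
\item The principal even parts of the Haagerup and extended Haagerup subfactors have minimal fields of definition $\Q(\lambda_0)$ and $\Q(\lambda_1)$, where $\lambda_\ell^2$ is a real cyclotomic number \cite{MS}.
\item Gannon, Schopieray and Yadav \cite{GSY} found a non-cyclotomic modular category, disproving a conjecture of Davidovich, Hagge and Wang \cite{DHW}.
\item Stark units of real quadratic fields give infinitely many non-cyclotomic fusion categories \cite{RW,GRW}.
\item Galindo \cite{Gal} gave a descent criterion for a given category over a given field, and applied it to quantum groups and finite groups.
\item Godfard \cite{God1,God2} proved that each local system of conformal blocks of a braided fusion category is defined over a CM field.
\end{itemize}
The last result is the closest to ours. The same conclusion is false for fusion categories themselves, because $\Q(\lambda_0)$ has both real and non-real embeddings. Relatedly, a Galois conjugate of a Haagerup category has no Hermitian structure \cite{Yang}. To our knowledge, no field smaller than $\Qbar$ was known to suffice for all fusion categories.

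We give such a field.

\begin{thm}\label{thm:main}
Every fusion category over $\C$ has a complete rational form over a field $F(\sqrt{b_1},\dots,\sqrt{b_n})$, where $F$ is a totally real number field and the $b_i$ are real cyclotomic numbers.
\end{thm}

No braiding, pivotal structure or unitarity is assumed. The examples of \cite{MS} show that the square roots cannot be left out.

To be more precise, let $K$ be the field generated by the numbers $\sqrt{|X|^2}$, where $|X|^2$ is the squared norm of a simple object $X$ of $\cC$. If $\cC$ is spherical, $K$ is generated by the dimensions $d_X$. It is a real abelian extension of $\Q$. Write $c$ for complex conjugation and $\Qtr$ for the field of all totally real numbers, and put
\[
\Omega=\Qtr\bigl(\sqrt b : b \text{ real and cyclotomic}\bigr).
\]

\begin{thm}\label{thm:detailed}
The following hold for every fusion category $\cC$ over $\C$.
\begin{enumerate}
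\item\label{pa:commute} Let $\tau\in\Aut(\C/K)$. Applying the commutator $c\,\tau^{-1}c\,\tau$ to the associativity matrices of $\cC$ changes them only by a gauge transformation.
\item\label{pa:field} Let $n=[K:\Q]$, and choose $b_1,\dots,b_n\in K$ with $b_i$ negative at the $i$th real place of $K$ and positive at the others. Then $\cC$ has a complete rational form over $F(\sqrt{b_1},\dots,\sqrt{b_n})$ for some totally real number field $F$.
\item\label{pa:faithful} The nontrivial normal subgroup $\Gal(\Qbar/\Omega)$ of $\Gal(\Qbar/\Q)$ fixes the equivalence class of $\cC$. Every element of $\Omega$ of odd degree over $\Q$ is totally real.
\end{enumerate}
\end{thm}

Part \ref{pa:field} contains Theorem \ref{thm:main}. By part \ref{pa:faithful}, the Galois action on fusion categories is not faithful, and no fusion category needs $\sqrt[3]2$. Part \ref{pa:commute} is the heart of the paper and takes up Sections \ref{sec:polarization}--\ref{sec:commute}. Parts \ref{pa:field} and \ref{pa:faithful} are deduced from it in Section \ref{sec:galois}.

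The proof borrows a principle from the theory of complex multiplication: a positive involution is canonical, so it commutes with Galois automorphisms. A fusion category has no positive involution in general, so we work with its Drinfel'd center $\cZ$. Starting from Godfard's Hodge structures, we construct a conjugate-linear duality $D$ on $\cZ$ with a positivity property. The category $\cC$ corresponds to a Lagrangian algebra $L$ in $\cZ$, and the opposite of its complex conjugate corresponds to $DL$. A Perron--Frobenius argument then singles out one simple object in the bimodule category relating the two. This object is characterized by an inequality between dimensions. Since dimensions lie in $K$, the characterization is preserved by $\Aut(\C/K)$.

\section{Background}\label{sec:background}

\subsection{Fields of definition}
Our general reference is \cite{EGNO}. For simple objects $x,y,z$ of a fusion category write $V_{xy}^z=\Hom(z,x\otimes y)$. A choice of bases in these spaces turns the associator into a collection of matrices, and a change of bases is called a \emph{gauge transformation}. The category has a \emph{complete rational form}, or split form, over $k\subset\C$ if in some gauge all the matrix entries lie in $k$; see \cite[\S 2.1]{MS} and \cite{Gal}.

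For $\gamma\in\Aut(\C)$, let $\cC^\gamma$ have the same objects and morphisms as $\cC$, with $\lambda\in\C$ acting as $\gamma^{-1}(\lambda)$. Its structure constants are the images under $\gamma$ of those of $\cC$. Let $\Gamma(\cC)$ be the group of those $\gamma$ for which $\cC$ has a $\gamma$-semilinear tensor autoequivalence fixing the isomorphism class of every simple object. Equivalently, $\gamma$ changes the associativity matrices by a gauge transformation. We have $\Gamma(\cC^\sigma)=\sigma\Gamma(\cC)\sigma^{-1}$.

Every fusion category $\cC$ is the de-equivariantization of a spherical fusion category $\widetilde\cC$, its pivotalization, by a central copy of $\mathrm{Rep}(\Z/2\Z)$. Each simple object $X$ of $\cC$ has two simple lifts, of dimensions $\pm\sqrt{|X|^2}$ \cite[\S 7.21]{EGNO}. So $\cC$ and $\widetilde\cC$ have the same field $K$. This field is real by \cite[Theorem 2.3]{ENO} and cyclotomic by \cite[Theorem 8.51]{ENO}. In particular, all Galois conjugates of $\cC$ have the same field $K$.

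\subsection{Lagrangian algebras and convolution}\label{sec:convolution}
From here to the end of Section \ref{sec:PF}, $\cC$ is spherical. Its center $\cZ$ is then a modular category. For $X\in\cZ$ and $x\in\Irr\cZ$ we write $X_x=\Hom(x,X)$, so that
\begin{equation}\label{eq:tensor}
(X\otimes X')_z=\bigoplus_{x,y}X_x\otimes X'_y\otimes V_{xy}^z .
\end{equation}

An algebra $L$ is \emph{\'etale} if it is commutative and separable, and \emph{connected} if $\dim\Hom(\one,L)=1$. We use the following facts from \cite[\S\S 3--4]{DMNO}.
\begin{itemize}
\item A connected \'etale algebra $L$ in a nondegenerate braided fusion category $\cE$ satisfies $\FP(L)^2\le\FP(\cE)$. It is called \emph{Lagrangian} if equality holds.
\item The Lagrangian algebras in $\cZ$ correspond to the indecomposable semisimple $\cC$-module categories. The category $\cZ_L$ of $L$-modules is the dual fusion category, and $L$ is induced from its unit object.
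\end{itemize}
A fusion category has only finitely many connected separable algebras up to isomorphism, because it has only finitely many indecomposable semisimple module categories \cite[Corollary 2.35]{ENO}.

Let $L_0\in\cZ$ be induced from the unit of $\cC$, so that $\cZ_{L_0}\simeq\cC$. Let $\cL$ be a set of representatives for the connected \'etale algebras which are isomorphic to $L_0$ \emph{as objects}. It is a finite set of Lagrangian algebras, all with trivial twist. Each $L\in\cL$, with product $m$ and unit $\eta$, has a unique Frobenius structure $(\Delta,\epsilon)$ with $\epsilon\eta=1$, and $\Delta$ is cocommutative.

For $L,L'\in\cL$ and $f,g\in\Hom(L,L')$, define
\[
f*g=m'(f\otimes g)\Delta,\qquad \omega(f)=\epsilon' f\eta\in\C .
\]
The convolution $*$ is commutative and associative, with unit $\eta'\epsilon$. The word \emph{idempotent} will always refer to convolution. The next lemma is well known in substance; compare \cite{BJ}.

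\begin{lem}\label{lem:convolution}
Let $L,L'\in\cL$.
\begin{enumerate}
\item The algebra $(\Hom(L,L'),*)$ is a product of copies of $\C$.
\item If $e$ is a minimal idempotent, then $\omega(e)$ is a nonzero element of $K$. In the bases of minimal idempotents, the actions of $\End(L)$ and $\End(L')$ on $\Hom(L,L')$ by composition have structure constants in $K$.
\item The minimal idempotents $e_X$ of $\End(L)$ are indexed by the simple objects $X$ of $\cZ_L$. This indexing is natural with respect to semilinear braided equivalences.
\end{enumerate}
\end{lem}

\begin{proof}
Let $U\colon\cZ\to\cZ_L$ and $U'\colon\cZ\to\cZ_{L'}$ be the free module functors. They are pivotal functors to spherical categories \cite{KO}. Let $\cM$ be the invertible bimodule category relating $\cZ_L$ and $\cZ_{L'}$. As an algebra,
\begin{equation}\label{eq:coend}
U'(L)\cong\bigoplus_{N\in\Irr\cM}N^*\otimes N ,
\end{equation}
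a direct product of connected separable algebras \cite[\S 4.2]{DMNO}. Since $L$ has trivial twist, these are symmetric Frobenius algebras. The Morita context is therefore spherical \cite[\S 5]{Mug}. So each simple $N$ has a dimension $d_N\ne0$, and $\sum_Nd_N^2=\dim\cC$.

For $x\in\cZ$ we have $\Hom(x,L)=\Hom(Ux,\one)$ and $\Hom(x,L')=\Hom(U'x,\one)$. Using the half-braiding to draw an $N$-loop around a morphism $Ux\to\one$ gives a morphism $U'x\to\one$. By Yoneda's lemma this defines $[N]\colon L\to L'$. The assignment $N\mapsto[N]$ is additive and turns tensor products into compositions. On the summand $\one$ of $L$, the morphism $[N]$ acts as $d_N$.

Under the identification $\Hom(L,L')=\Hom(U'L,\one)$, convolution is dual to the coproduct of $U'L$, and $[N]$ is evaluation on the $N$th factor of \eqref{eq:coend}. So the minimal idempotents $e_N$ are nonzero multiples of the $[N]$. This proves the first and third claims.

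Put $r=\sum_Nd_N[N]$. Then $r\circ[X]=d_Xr$ for all $X\in\cZ_L$. The character $[X]\mapsto d_X$ of $(\End(L),\circ)$ belongs to the summand $\one$, so $r$ vanishes on all other summands of $L$. Hence $r/\dim\cC=\eta'\epsilon=\sum_Ne_N$, and therefore
\[
e_N=\frac{d_N}{\dim\cC}\,[N],\qquad \omega(e_N)=\frac{d_N^2}{\dim\cC}.
\]
It remains to check that the products $d_Nd_{N'}$ and the dimensions in $\cZ_L$ and $\cZ_{L'}$ lie in $K$. First take $L=L_0$. Then $d_Nd_{N'}$ is the dimension of $N\otimes N'^*\in\cC$. For $X\in\cZ_{L'}$, the number $d_N^2d_X$ is the dimension of $N\otimes X\otimes N^*\in\cC$. So every $\cZ_{L'}$ has dimensions in $K$, and the same argument now applies to any $L$.
\end{proof}

\subsection{Hodge structures}
The spaces $\Hom(z,x_1\otimes\dots\otimes x_n)$, for simple objects of $\cZ$, are the fibres of flat bundles on smooth proper Deligne--Mumford stacks of genus zero curves. These bundles form the \emph{ribbon functor} of $\cZ$; see \cite{BK,God1}. A bracketing $T$ of the tensor product gives a maximally degenerate curve. There the gluing isomorphisms write the fibre as a direct sum of tensor products of spaces $V_{xy}^z$, with one factor for each vertex of $T$. Associators are given by parallel transport. Braids are given by parallel transport followed by a permutation isomorphism.

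\begin{thm}[Godfard \cite{God1,God2}]\label{thm:godfard}
These flat bundles carry polarizable complex variations of Hodge structure, with rational bidegrees, for which all gluing, vacuum and permutation isomorphisms are isomorphisms of variations of Hodge structure.
\end{thm}

Let $\delta$ be the operator on $V_{xy}^z$ which multiplies a vector of type $(p,q)$ by $p$. It vanishes when $x$ or $y$ is $\one$. By \eqref{eq:tensor} it defines a natural endomorphism $\delta$ of every $X\otimes X'$. For a bracketing $T$, let $\delta^T$ be the sum of the operators $\delta$ at the vertices of $T$. By compatibility with gluing, this is the Hodge degree at the corresponding degenerate curve. Put $W=e^{\pi i\delta}$ and $W^T=e^{\pi i\delta^T}$.

We identify different bracketings using the associator. Sesquilinear forms are linear in the first variable. The following corollary is all the Hodge theory we need.

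\begin{cor}\label{cor:hodge}\leavevmode
\begin{enumerate}
\item\label{pa:fixed} Suppose the $x_i$ have trivial twist. If $v$ is a vector or covector on $\Hom(z,x_1\otimes\dots\otimes x_n)$ fixed by the pure braid group, then the result of applying $\delta^T$ to $v$ does not depend on $T$.
\item\label{pa:positive} The spaces $\Hom(\one,x_1\otimes\dots\otimes x_n)$ carry sesquilinear forms $H$, preserved by all braids, such that $H(v,W^Tv)>0$ for all $T$ and all $v\neq0$.
\end{enumerate}
\end{cor}

\begin{proof}
In the first part, $v$ is a flat section of the bundle or of its dual. By the theorem of the fixed part \cite[Theorem 7.22]{Sch}, \cite[\S 1]{Del}, its Hodge components are flat.

For the second part, the Hodge bundles with $p$ in a fixed class modulo $\Z$ add up to a flat subbundle. On each such subbundle, multiply a polarization by a suitable phase. This gives a flat form with $H(v,e^{\pi i\delta}v)>0$ at every point of the stack. The pullback of such a form by a braid has the same property, since permutation isomorphisms respect the Hodge structures. Now sum the pullbacks by $n!$ braids representing all permutations.
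\end{proof}

\section{A positive duality on the center}\label{sec:polarization}

The forms $H$ need not be compatible with gluing. This section replaces them by forms which are compatible, and which are adapted to the algebras in $\cL$.

Call a family $h$ of nondegenerate sesquilinear forms on the spaces $V_{xy}^z$ \emph{coherent} if it is the standard form when $x$ or $y$ is $\one$, and if all associators and braidings preserve the induced forms.

\begin{prop}\label{prop:polarization}
There are a coherent family $h$ and positive definite Hermitian forms $\langle\ ,\ \rangle$ on the spaces $V_{xy}^z$ with the following property. If $w\in V_{xy}^z$ is a component of the coproduct of some $L\in\cL$, then $h(v,w)=\langle v,w\rangle$ for all $v$.
\end{prop}

Here a \emph{component} is a vector obtained from $\Delta\colon L_z\to L_x\otimes L_y\otimes V_{xy}^z$ by contracting with a vector and two covectors. The proof occupies the three lemmas below.

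We will obtain $h$ from an algebra in $\cE=\cZ\boxtimes\cZ^c$, using a Nullstellensatz.

\begin{lem}\label{lem:simple}
Let $S$ be a simple commutative algebra in $\mathrm{Ind}(\cE)$ which is a countable direct sum of simple objects. Then $S$ is a connected \'etale algebra in $\cE$.
\end{lem}

\begin{proof}
By commutativity, $S$ is simple as a left $S$-module. Its endomorphism ring $\Hom(\one,S)$ is a division algebra of countable dimension over $\C$, so it equals $\C$.

Let $y\in\cE$ be simple, and let $w_1,\dots,w_r\colon y\to S$ be linearly independent. The corresponding module map $S\otimes y\to S^{\oplus r}$ is surjective by Schur's lemma. Iterating, $S\otimes y^{\otimes k}\to S^{\oplus r^k}$ is surjective. So the $r^k$ products $w_{i_1}\cdots w_{i_k}\colon y^{\otimes k}\to S$ are linearly independent. By commutativity, each of them is a product with $i_1\le\dots\le i_k$ precomposed with a braid. Therefore
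\[
r^k\le(k+1)^r\dim\End(y^{\otimes k})\le(k+1)^r\FP(y)^{2k}.
\]
Letting $k\to\infty$ gives $r\le\FP(y)^2$. Thus $S$ has finite length.

A simple algebra in a finite tensor category is exact \cite{CST}. So the category of $S$-modules is semisimple, and $S$ is separable \cite[Proposition 2.7]{DMNO}.
\end{proof}

\begin{lem}\label{lem:positive}
There is a coherent family $h$ such that $\langle v,w\rangle=h(v,Ww)$ is Hermitian and positive definite on every $V_{xy}^z$.
\end{lem}

\begin{proof}
Let $Y=\bigoplus_{x\in\Irr\cZ}x\boxtimes\bar x\in\cE$, where $\bar x$ denotes $x$ as an object of $\cZ^c$. Let
\[
A=\bigoplus_{n\ge0}(Y^{\otimes n})_{B_n}
\]
be the sum of the coinvariants of the braid groups. This is the free commutative algebra on $Y$. It is graded by $\Z^{\Irr\cZ}$, by counting the factors of each kind.

The commutative ring $R=\Hom(\one,A)$ is the space of braid coinvariants of the sum of all the spaces $V\otimes\overline V$ with $V=\Hom(\one,x_1\otimes\dots\otimes x_n)$. For a bracketing $T$ and a nonzero $v\in V$, let $\{v\}_T\in R$ be the class of $v\otimes\overline{W^Tv}$. Then
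\[
\{v\}_T\,\{v'\}_{T'}=\{v\otimes v'\}_{(T)(T')}.
\]
So the set $\cP$ of nonempty finite sums of such classes is closed under addition, multiplication and positive scalars. The forms $H$ of Corollary \ref{cor:hodge} define a linear functional on $R$ which is strictly positive on $\cP$. Hence
\begin{equation}\label{eq:nonnilpotent}
\text{no element of $\cP$ is nilpotent.}
\end{equation}
Choose nonzero vectors $u_x\in\Hom(\one,x\otimes x^*)$, and put $u=\prod_x\{u_x\}\in\cP$.

Call an algebra map $\xi\colon A\to S$ a \emph{point} if $S$ is a connected \'etale algebra in $\cE$ and $\xi(u)\neq0$. A point gives a character $\xi\colon R\to\C$. It is nonzero on every summand of $Y$, and
\[
\FP(Y)^2=\FP(\cE)\ge\FP(S)^2 .
\]
So $\xi$ restricts to an isomorphism $Y\to S$. There are finitely many algebras $S$. Therefore the points fall into finitely many orbits under the torus $(\C^\times)^{\Irr\cZ}$ which rescales the summands of $Y$. Let $\xi_1,\dots,\xi_s$ represent the orbits. (We do not yet know that $s>0$.)

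Call $\xi_i$ \emph{bad} if there are homogeneous $p,p'\in\cP$ of the same degree such that $\xi_i(p)$ and $\xi_i(p')$ are nonzero and their ratio $\zeta$ is not a positive real number. In that case $0$ lies in the convex hull of the powers of $\zeta$. So $\sum_{j=0}^Na_j\zeta^j=0$ for some $a_j\ge0$, not all zero. The element $q_i=\sum_ja_jp^j(p')^{N-j}$ of $\cP$ is homogeneous, and it vanishes on the whole orbit of $\xi_i$.

Suppose all the $\xi_i$ are bad. Then $q=uq_1\cdots q_s\in\cP$ vanishes at every point. By \eqref{eq:nonnilpotent}, the algebra $A[q^{-1}]$ is nonzero, so it has a simple quotient. By Lemma \ref{lem:simple} this quotient gives a point at which $q\ne0$, a contradiction.

So some point $\xi$ is not bad. For homogeneous $p\in\cP$ with $\xi(p)\neq0$, the argument of $\xi(p)$ depends only on the degree of $p$. This defines a homomorphism from a submonoid of $\Z^{\Irr\cZ}$ to the circle group. It extends to $\Z^{\Irr\cZ}$ because the circle group is divisible. After rescaling $\xi$ we may thus assume that $\xi\ge0$ on $\cP$. A further positive rescaling makes $\one\boxtimes\bar\one\to S$ the unit of $S$.

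Use $\xi$ to regard $Y$ as a commutative algebra. Its product gives linear maps $V_{xy}^z\otimes\overline{V_{xy}^z}\to\C$, that is, sesquilinear forms $h$. The unit, associativity and commutativity axioms say that $h$ is coherent, apart from nondegeneracy. The induced form on $\Hom(\one,x_1\otimes\dots\otimes x_n)$ satisfies
\[
h(v,W^Tv)=\xi(\{v\}_T)\ge0 .
\]
In particular $h(u_z,Wu_z)>0$, since $\xi(u)\ne0$. Applying the inequality to $(v\otimes1)u_z$ shows that $h(v,Wv)\ge0$ for every $v\in V_{xy}^z$. So $h(v,Ww)$ is Hermitian and positive semidefinite.

It remains to prove nondegeneracy. Suppose that $0\neq v\in V_{xy}^z$ and $h(v,-)=0$. For any $w\in V_{y^*x^*}^{z^*}$, the vector
\[
v'=(v\otimes w)u_z\in\Hom(\one,x\otimes y\otimes y^*\otimes x^*)
\]
satisfies $h(v',-)=0$. Consider the bracketing $x\otimes((y\otimes y^*)\otimes x^*)$. The summand in which $y\otimes y^*$ fuses to $\one$ is a line, orthogonal to the other summands. The form $h$ is nonzero on this line, because $h(u_x,u_x)h(u_y,u_y)\neq0$. By rigidity we can choose $w$ so that $v'$ has a nonzero component in this line. This is a contradiction.
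\end{proof}

\begin{lem}\label{lem:weights}
There are numbers $\phi_x\in\C$, with $\phi_\one=0$, such that $\delta w=(\phi_x+\phi_y-\phi_z)w$ for every component $w\in V_{xy}^z$ of the coproduct of any $L\in\cL$.
\end{lem}

\begin{proof}
Let $B=\bigoplus_{L\in\cL}L$, with the componentwise product $m$ and coproduct $\Delta$. The morphism $m(m\otimes1)=m(1\otimes m)$ is invariant under pure braids. By Corollary \ref{cor:hodge}(\ref{pa:fixed}), composing it with $\delta^T$ gives the same result for both bracketings. For $\mu=m\delta$ this reads
\[
\mu(m\otimes1)+m(\mu\otimes1)=\mu(1\otimes m)+m(1\otimes\mu).
\]
So $\mu$ is a Hochschild $2$-cocycle. As $B$ is separable, $\mu$ is a coboundary. The dual argument applies to $\Delta$. We obtain $\phi,\psi\in\End(B)$ with
\[
m\delta=m(\phi\otimes1+1\otimes\phi)-\phi m,\qquad
\delta\Delta=(\psi\otimes1+1\otimes\psi)\Delta-\Delta\psi .
\]
Put $\partial f=\phi f-f\psi$ for $f\in\End(B)$. Since $\delta$ commutes with $f\otimes g$, these two identities give
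\[
\partial(f*g)=\partial f*g+f*\partial g .
\]
By Lemma \ref{lem:convolution}, $(\End(B),*)$ is a product of copies of $\C$, so it has no nonzero derivations. Thus $\phi f=f\psi$ for all $f$. It follows that $\phi=\psi$, and that this endomorphism acts on each $B_x$ by a scalar $\phi_x$. Set $\phi_x=0$ when $B_x=0$.

The formula for $\delta\Delta$ is now the claim. Applied to a nonzero component in $V_{\one\one}^\one$, it gives $\phi_\one=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:polarization}]
Take $h$ and $\langle\ ,\ \rangle$ from Lemma \ref{lem:positive}, and put $s_x=e^{\pi i\phi_x}$. A component $w\in V_{xy}^z$ satisfies $Ww=s_xs_ys_z^{-1}w$, so
\[
\langle v,w\rangle=\overline{s_xs_ys_z^{-1}}\;h(v,w).
\]
Multiply $h$ on each $V_{xy}^z$ by $\overline{s_xs_ys_z^{-1}}$. The new family is still coherent, and it has the required property.
\end{proof}

For $X\in\cZ$, let $DX$ be the object with $(DX)_x=\overline{X_x}^{\,*}$. Then $D$ is a contravariant, conjugate-linear equivalence which fixes every simple object. A morphism $f\colon X\to DX'$ is the same as a family of sesquilinear pairings $X_x\times X'_x\to\C$.

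By \eqref{eq:tensor}, the forms $h$ give isomorphisms $DX\otimes DX'\to D(X\otimes X')$. Coherence says that these make $D$ monoidal, and that $D$ takes the braiding of $X,X'$ to the inverse of the braiding of $DX,DX'$.

For $L\in\cL$, the object $DL$ is therefore a connected \'etale algebra, with product $D\Delta$ and coproduct $Dm$. So $D$ permutes the isomorphism classes in $\cL$. It also takes the minimal idempotents of $\End(L)$ to those of $\End(DL)$.

\section{The Perron--Frobenius idempotent}\label{sec:PF}

We now find a distinguished minimal idempotent in $\Hom(L,DL)$ and characterize it by an inequality. Below, $\Tr$ denotes the trace of the regular representation of $(\End(L),\circ)$.

\begin{prop}\label{prop:PF}
For each $L\in\cL$ there is a minimal idempotent $p_L\in\Hom(L,DL)$, invertible as a morphism and with $\omega(p_L)>0$, such that the following hold.
\begin{enumerate}
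\item\label{pa:inequality} For $L,L'\in\cL$, every minimal idempotent $e\in\Hom(L,DL')$ satisfies
\[
\omega(e)^2\ge\omega(p_L)\,\omega(p_{L'}).
\]
If equality holds, there is an algebra isomorphism $\alpha\colon DL'\to DL$ with $\alpha\circ e=p_L$.
\item\label{pa:gram} The matrix
\[
G_{XY}=\Tr\bigl(e_X\circ p_L^{-1}\circ D(e_Y)\circ p_L\bigr),\qquad X,Y\in\Irr\cZ_L,
\]
has entries in $K$ and is positive definite.
\end{enumerate}
\end{prop}

\begin{proof}
Regard elements of $\Hom(L,DL')$ as pairings. Then $\omega(f)=f(\eta,\eta')$. By Proposition \ref{prop:polarization}, convolution is given by
\begin{equation}\label{eq:schur}
(f*g)(a,a')=\bigl(f\otimes g\otimes\langle\ ,\ \rangle\bigr)(\Delta a,\Delta'a').
\end{equation}
In particular, a convolution of positive semidefinite forms on $L$ is positive semidefinite. The same holds for forms on $L\oplus L'$, where convolution is computed block by block.

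The copairing $\Delta\eta$ is nondegenerate. So it identifies $a\in L_x$ with a linear functional $\varphi_a$ on $L_{x^*}$, once we choose a unit vector in the line $V_{xx^*}^\one$. For $a\in L_x$ and $a'\in L'_x$, put $f_{a,a'}(b,b')=\varphi_a(b)\overline{\varphi_{a'}(b')}$. By \eqref{eq:schur},
\[
\omega(g*f_{a,a'})=g(a,a')\qquad\text{for all }g .
\]
For a minimal idempotent $e$, let $\chi_e$ be the character defined by $f*e=\chi_e(f)e$. Taking $g=e$ gives
\begin{equation}\label{eq:character}
\chi_e(f_{a,a'})=e(a,a')/\omega(e).
\end{equation}

\emph{Construction of $p_L$.} The positive semidefinite forms on $L$ make up a closed, pointed, convex cone which spans $\Hom(L,DL)$. Convolution by an element of the cone preserves the cone, so it has an eigenvector there by the Perron--Frobenius theorem. These operators commute. Intersecting the cone with one eigenspace after another, we find a common eigenvector in the cone.

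This vector has the form $\lambda p$ with $p$ a minimal idempotent. Its square $\lambda^2p$ is also in the cone, so $\lambda>0$. Hence $p_L:=p$ lies in the cone, $\omega(p)>0$, and $\chi_p\ge0$ on the cone.

We claim that $\chi_p(f)>0$ for every nonzero $f$ in the cone. Choose $a$ with $f(a,a)>0$, and put $g=f*f_{a,a}$, so that $\omega(g)>0$. The part of $g$ supported on $L_\one$ is $\omega(g)$ times the unit for convolution, and the rest of $g$ lies in the cone. Therefore
\[
\chi_p(f)\chi_p(f_{a,a})=\chi_p(g)\ge\omega(g)>0,
\]
which proves the claim. By \eqref{eq:character}, $p_L$ is positive definite. In particular it is invertible.

\emph{Part \ref{pa:gram}.} Use $p_L$ as an inner product on each $L_x$. Then $p_L^{-1}\circ D(f)\circ p_L$ is the adjoint $f^\dagger$ of $f\in\End(L)$. So $G$ is the Gram matrix of the basis $e_X$ for the inner product $\Tr(fg^\dagger)$. Its entries lie in $K$ by Lemma \ref{lem:convolution}, because $p_L$ and $D(e_Y)$ are minimal idempotents.

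\emph{The inequality.} Write $p=p_L$ and $p'=p_{L'}$. Let $\|f\|$ be the operator norm of a pairing with respect to these inner products. By \eqref{eq:schur}, the equation $p*p=p$ says that $\Delta$ is an isometry, and likewise for $\Delta'$. Hence $\|f*g\|\le\|f\|\,\|g\|$. For a minimal idempotent $e$ this gives
\[
|\chi_e(f)|\le\|f\|\qquad\text{and}\qquad\|e\|\ge1 .
\]
Since $\chi_p$ and $\chi_{p'}$ are strictly positive on their cones, there is a constant $M$ such that $\|f\|\le M\chi_p(f)$ on the first cone and $\|f\|\le M\chi_{p'}(f)$ on the second.

Let $a\in L_x$ and $a'\in L'_x$. The form on $L\oplus L'$ with blocks $f_{a,a}$, $f_{a,a'}$, $f_{a',a}$, $f_{a',a'}$ is positive semidefinite, and so is its $k$th convolution power. By the Cauchy--Schwarz inequality,
\[
|\chi_e(f_{a,a'})|^{2k}\le\|f_{a,a'}^{*k}\|^2\le\|f_{a,a}^{*k}\|\,\|f_{a',a'}^{*k}\|\le M^2\chi_p(f_{a,a})^k\chi_{p'}(f_{a',a'})^k .
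\]
Take $k$th roots, let $k\to\infty$, and use \eqref{eq:character}. The result is
\[
\frac{|e(a,a')|^2}{\omega(e)^2}\le\frac{p(a,a)}{\omega(p)}\cdot\frac{p'(a',a')}{\omega(p')} .
\]
(The number $\omega(e)$ is real because it lies in $K$.) Thus
\[
1\le\|e\|^2\le\frac{\omega(e)^2}{\omega(p)\,\omega(p')} .
\]

\emph{The case of equality.} Now $\|e\|=1$. So $e(a,a')=p'(ta,a')$ for a contraction $t\colon L\to L'$. We have
\[
\omega(e)=\omega(e*e)=\langle(t\otimes t)\Delta\eta,\Delta'\eta'\rangle,\qquad\|\Delta\eta\|^2=\omega(p),\qquad\|\Delta'\eta'\|^2=\omega(p').
\]
Equality forces $t\otimes t$ to preserve the norm of $\Delta\eta$. Then $\Delta\eta$ lies in the tensor square of the kernel of $1-t^\dagger t$. Since $\Delta\eta$ is nondegenerate, $t$ is an isometry. It is bijective because $L$ and $L'$ are isomorphic as objects.

The equation $e*e=e$ reads $t=(\Delta')^\dagger(t\otimes t)\Delta$. The maps $t$, $\Delta'$ and $(t\otimes t)\Delta$ are all isometries, so $\Delta't=(t\otimes t)\Delta$. Thus $t$ is an isomorphism of coalgebras, and $\alpha=Dt\colon DL'\to DL$ is an isomorphism of algebras. Finally,
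\[
(\alpha\circ e)(a,b)=e(a,tb)=p'(ta,tb)=p(a,b).\qedhere
\]
\end{proof}

\section{Commuting with complex conjugation}\label{sec:commute}

Here we prove part \ref{pa:commute} of Theorem \ref{thm:detailed}, which says that $c\,\tau^{-1}c\,\tau\in\Gamma(\cC)$ for all $\tau\in\Aut(\C/K)$. Assume first that $\cC$ is spherical.

The center $\cZ^\tau$ of $\cC^\tau$ has the same objects, morphisms, algebras and idempotents as $\cZ$. Applying Sections \ref{sec:polarization} and \ref{sec:PF} to $\cZ^\tau$ gives a second duality $D'$, and minimal idempotents $p'_L\in\Hom(L,D'L)$. As a functor on $\cZ$, the duality $D'$ is semilinear with respect to $\tau^{-1}c\,\tau$.

All the numbers in Proposition \ref{prop:PF} lie in $K$. They therefore have the same values whether they are computed in $\cZ$ or in $\cZ^\tau$. So the conclusions of that proposition hold in $\cZ$ for $D'$ and $p'$, as well as for $D$ and $p$.

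\begin{lem}\label{lem:unique}
For each $L\in\cL$ there is an algebra isomorphism $\alpha\colon D'L\to DL$ such that $\alpha\circ D'(e_X)\circ\alpha^{-1}=D(e_X)$ for all $X\in\Irr\cZ_L$.
\end{lem}

\begin{proof}
Define a permutation $\pi$ of $\cL$ by $D'L\cong D(\pi L)$. Regard $p'_L$ as a minimal idempotent in $\Hom(L,D(\pi L))$. Proposition \ref{prop:PF}(\ref{pa:inequality}) gives
\begin{equation}\label{eq:compare}
\omega(p'_L)^2\ge\omega(p_L)\,\omega(p_{\pi L}).
\end{equation}
Multiplying over all $L\in\cL$ shows that $\prod_L\omega(p'_L)\ge\prod_L\omega(p_L)$. Exchanging the roles of $D$ and $D'$ gives the reverse inequality. So \eqref{eq:compare} is an equality for every $L$. Hence there is an algebra isomorphism $\alpha\colon D'L\to DL$ with $\alpha\circ p'_L=p_L$.

Conjugation by $\alpha$ preserves convolution. So there is a permutation $\rho$ of $\Irr\cZ_L$ with $\alpha\circ D'(e_Y)\circ\alpha^{-1}=D(e_{\rho Y})$, and then
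\[
(p'_L)^{-1}\circ D'(e_Y)\circ p'_L=p_L^{-1}\circ D(e_{\rho Y})\circ p_L .
\]
The two matrices of Proposition \ref{prop:PF}(\ref{pa:gram}) are thus related by $G'_{XY}=G_{X,\rho Y}$. In other words, $G^{-1}G'$ is the permutation matrix of $\rho$. Since $G$ and $G'$ are positive definite, all eigenvalues of $G^{-1}G'$ are positive. So $\rho$ is the identity.
\end{proof}

Let $\Theta=D^{-1}D'$. This is a covariant braided autoequivalence of $\cZ$. It is semilinear with respect to $c\,\tau^{-1}c\,\tau$, and it fixes every simple object. By Lemma \ref{lem:unique}, there is an algebra isomorphism $L_0\cong\Theta L_0$ which matches $e_X$ with $\Theta(e_X)$ for every $X$. So $\Theta$ induces a semilinear tensor autoequivalence of $\cZ_{L_0}\simeq\cC$. By Lemma \ref{lem:convolution}(3), it fixes every simple object of $\cC$. This settles the spherical case.

For general $\cC$, apply the spherical case to the pivotalization $\widetilde\cC$. The resulting autoequivalence of $\widetilde\cC$ acts on the center by $\Theta$, which fixes every simple object. It therefore preserves the regular algebra of the central subcategory $\mathrm{Rep}(\Z/2\Z)$, whose algebra structure is unique up to isomorphism. So it descends to the de-equivariantization $\cC$. Every simple object of $\cC$ is the image of a simple object of $\widetilde\cC$, and is therefore fixed. This completes the proof of part \ref{pa:commute}.

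\section{Galois conjugates and descent}\label{sec:galois}

It remains to turn part \ref{pa:commute} of Theorem \ref{thm:detailed} into a statement about fields. Put
\[
\Omega_K=\Qtr(\sqrt b:b\in K).
\]
The square root of a totally positive, totally real number is totally real. Hence $\Omega_K=\Qtr(\sqrt{b_1},\dots,\sqrt{b_n})$ for any $b_i$ as in part \ref{pa:field}.

By a \emph{complex conjugation} we now mean any conjugate of $c$ in $\Gal(\Qbar/\Q)$. Let $N_K$ be the closed subgroup generated by the commutators of complex conjugations with elements of $\Gal(\Qbar/K)$. It is a normal subgroup, and it fixes $K$.

\begin{lem}\label{lem:galois}
The fixed field of $N_K$ is contained in $\Omega_K$.
\end{lem}

\begin{proof}
Let $E\supset K$ be a finite Galois extension of $\Q$ fixed by $N_K$, and put $J=\Gal(E/K)$. Since $K$ is totally real, all complex conjugations of $E$ lie in $J$. By assumption they are central in $J$. So they generate an elementary abelian $2$-group. Its fixed field $E^+$ is totally real, and $E$ is generated over $E^+$ by square roots of elements $a\in E^+$.

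Fix such an $a$, and let $g\in\Gal(E/\Q)$. The number $g(a)$ is positive exactly when $g^{-1}cg$ fixes $\sqrt a$. Since $c$ commutes with $J$, the element $g^{-1}cg$ depends only on the coset $Jg$, that is, on $g|_K$. So there is $b\in K$ with the same sign as $a$ under every embedding. Then $\sqrt{ab}$ is totally real, and $\sqrt a=\sqrt{ab}/\sqrt b\in\Omega_K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:detailed}, parts \ref{pa:field} and \ref{pa:faithful}]
The associativity matrices with the fusion rules of $\cC$ form a variety over $\Q$. The group of gauge transformations acts on it, and is a product of general linear groups. By Ocneanu rigidity \cite[\S 2.7]{ENO} there are finitely many orbits. So the orbit $O$ of $\cC$ is defined over $\Qbar$, and its stabilizer in $\Gal(\Qbar/\Q)$ is open. This stabilizer is the image of $\Gamma(\cC)$.

Apply part \ref{pa:commute} to all the Galois conjugates $\cC^\sigma$, which have the same field $K$. It shows that the stabilizer contains $N_K$. By Lemma \ref{lem:galois}, $O$ is defined over $\Omega_K$. Thus $O$ is a homogeneous space over $\Omega_K$ for a connected linear algebraic group.

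The field $\Omega_K$ contains $\sqrt{-1}$ and all totally real numbers, so it contains all roots of unity. It therefore has dimension at most $1$ in the sense of \cite[II.3.3]{Ser}. Over a perfect field of dimension at most $1$, every homogeneous space of a connected linear algebraic group has a rational point, by a theorem of Springer \cite[III.2.4]{Ser}. So in some gauge the associativity matrices of $\cC$ have entries in $\Omega_K$. There are finitely many entries, and they lie in $F(\sqrt{b_1},\dots,\sqrt{b_n})$ for some totally real number field $F$. This proves part \ref{pa:field}.

Since $\Omega_K\subset\Omega$, the group $\Gal(\Qbar/\Omega)$ fixes $\cC$. The field $\Omega$ is Galois over $\Q$, and it is a union of multiquadratic extensions of $\Qtr$. Let $a\in\Omega$ have odd degree over $\Q$. Then $[\Qtr(a):\Qtr]$ is a power of $2$. It also divides $[\Q(a):\Q]$, because $\Qtr$ is Galois over $\Q$. So $a\in\Qtr$. In particular $\sqrt[3]2\notin\Omega$, and $\Gal(\Qbar/\Omega)$ is nontrivial. This proves part \ref{pa:faithful}.
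\end{proof}

Any number which can be computed rationally from the associativity matrices, independently of the gauge, lies in $\Omega_K$. This applies to the normalized twisted moments of \cite{MS}. It also gives a restriction on $3$-manifold invariants.

\begin{cor}
If $\cC$ is spherical, then its Turaev--Viro invariants of closed oriented $3$-manifolds lie in $\Omega_K$.
\end{cor}

\begin{proof}
Take a complete rational form over $\Omega_K$, which contains $K$. On a simple object $X$, the spherical structure is the unique isomorphism $X\to X^{**}$ with trace $d_X\in K$. So it is defined over $\Omega_K$, and hence so is every term of the state sum.
\end{proof}

We finish with the original examples. For the principal even part of the Haagerup subfactor we have $K=\Q(\sqrt{13})$. By \cite{MS}, the minimal field of definition is $\Q(\lambda_0)$, where
\[
\lambda_0^2=\frac{1-\sqrt{13}}6 .
\]
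This number is negative at one real place of $K$ and positive at the other, so it can serve as $b_1$ in Theorem \ref{thm:detailed}. The Galois closure has dihedral Galois group of order $8$. Its two complex conjugations are distinct, and both are central in the subgroup fixing $K$, as part \ref{pa:commute} requires. For the extended Haagerup subfactor, $K$ is the cubic subfield of the $13$th cyclotomic field, and again $\lambda_1^2\in K$. In both cases the totally real field $F$ can be taken to be $K$.

Our argument places no restriction on $F$ in general. It shows that complex conjugations act centrally over $K$. The same statement for Frobenius elements would give a positive answer to the following question, which is also suggested by the appearance of Stark units in \cite{RW,GRW}.

\begin{question}
Does every fusion category have a complete rational form over an abelian extension of $K$?
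\end{question}

\begin{thebibliography}{DMNO}

\bibitem[BJ]{BJ} M. Bischoff and C. Jones, \emph{Computing fusion rules for spherical $G$-extensions of fusion categories}, Selecta Math. 28 (2022).

\bibitem[BK]{BK} B. Bakalov and A. Kirillov, Jr., \emph{Lectures on tensor categories and modular functors}, Amer. Math. Soc., 2001.

\bibitem[CST]{CST} K. Coulembier, M. Stroi\'nski and D. Tubbenhauer, \emph{Simple algebras and exact module categories}, arXiv:2501.06629.

\bibitem[Del]{Del} P. Deligne, \emph{Un th\'eor\`eme de finitude pour la monodromie}, in Discrete groups in geometry and analysis, Progr. Math. 67, Birkh\"auser, 1987.

\bibitem[DHW]{DHW} O. Davidovich, T. Hagge and Z. Wang, \emph{On arithmetic modular categories}, arXiv:1305.2229.

\bibitem[DMNO]{DMNO} A. Davydov, M. M\"uger, D. Nikshych and V. Ostrik, \emph{The Witt group of non-degenerate braided fusion categories}, J. Reine Angew. Math. 677 (2013), 135--177.

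\bibitem[EGNO]{EGNO} P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik, \emph{Tensor categories}, Amer. Math. Soc., 2015.

\bibitem[ENO]{ENO} P. Etingof, D. Nikshych and V. Ostrik, \emph{On fusion categories}, Ann. of Math. 162 (2005), 581--642.

\bibitem[Gal]{Gal} C. Galindo, \emph{On split forms of fusion categories}, arXiv:2608.23743.

\bibitem[God1]{God1} P. Godfard, \emph{Hodge structures on conformal blocks}, arXiv:2406.07459.

\bibitem[God2]{God2} P. Godfard, \emph{Semisimplicity of conformal blocks}, arXiv:2507.06318.

\bibitem[GRW]{GRW} S. Garoufalidis, D. Radchenko and C. Wheeler, \emph{Real quadratic fields and finite quantum dilogarithms II: traces of quantum modular cocycles}, arXiv:2611.12257.

\bibitem[GSY]{GSY} T. Gannon, A. Schopieray and H. Yadav, \emph{On Haagerup--Izumi fusion categories}, arXiv:2609.25185.

\bibitem[KO]{KO} A. Kirillov, Jr. and V. Ostrik, \emph{On a $q$-analogue of the McKay correspondence and the ADE classification of $\widehat{\mathfrak{sl}}_2$ conformal field theories}, Adv. Math. 171 (2002), 183--227.

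\bibitem[MS]{MS} K. Morrison and N. Snyder, \emph{Non-cyclotomic fusion categories}, arXiv:1002.0168.

\bibitem[M\"ug]{Mug} M. M\"uger, \emph{From subfactors to categories and topology I}, J. Pure Appl. Algebra 180 (2003), 81--157.

\bibitem[RW]{RW} D. Radchenko and C. Wheeler, \emph{Real quadratic fields and finite quantum dilogarithms I}, arXiv:2609.21892.

\bibitem[Sch]{Sch} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973), 211--319.

\bibitem[Ser]{Ser} J.-P. Serre, \emph{Galois cohomology}, Springer, 1997.

\bibitem[Yang]{Yang} H. Yang, \emph{A fusion category admitting no Hermitian structure}, arXiv:2611.40415.

\end{thebibliography}

\end{document}
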